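# Weak uniqueness for uniformly elliptic diffusions fails on every set of positive dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine on which closed sets a uniformly elliptic diffusion coefficient may be discontinuous without loss of uniqueness in law. In dimension $d\ge3$ they are exactly the sets of Hausdorff dimension zero: every closed set of positive dimension carries a counterexample that is smooth off the set. We also show that uniqueness in law fails in the plane for time-dependent coefficients, even if they are smooth away from the single point $x=0$.

## 1. Introduction

A *field* is a Borel function $a$, of $x\in\mathbb R^d$ or of $(t,x)$, whose values are nonnegative definite symmetric $d\times d$ matrices. It is *uniformly elliptic* if $\Lambda^{-1}I\le a\le\Lambda I$ for some $\Lambda$. In that case the equation
$$dX_t=\sqrt{2a(t,X_t)}\,d\mathbf w_t, \tag{1}$$
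with $\mathbf w$ a Brownian motion, has weak solutions [6, §2.6].

Uniqueness of their law is the question behind invariance principles for zero-drift random walks: does the limiting covariance determine the scaling limit? Georgiou, Mijatović and Wade [4] prove weak uniqueness, and deduce an invariance principle, for a class of fields with one point of discontinuity, which the process may visit infinitely often. We determine how large the set of discontinuities can be in results of this kind.

The question has an analytic form. A *good solution* of $\sum a_{ij}\partial_{ij}u=-F$ in a ball, with $u=\varphi$ on the boundary, is a uniform limit of the classical solutions for smooth fields $a_n\to a$ a.e. that have a common ellipticity constant. One asks whether good solutions are unique.

### Known results

Weak uniqueness holds for continuous uniformly elliptic fields. It holds for all measurable ones if $d=1$, and for all measurable *time-independent* ones if $d=2$ [15, Ch. 7]. It also holds for VMO fields [9] and for fields that are piecewise constant on polyhedra [1].

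For time-independent fields with no special structure, Caffarelli treated one point of discontinuity. Cerutti, Escauriaza and Fabes [3] treated countable sets with at most one cluster point, and Krylov [8] treated countable closed sets. The best result in this direction is the following.

**Safonov's theorem** [13]. *There is $\alpha=\alpha(d,\Lambda)>0$ such that good solutions are unique whenever $a$ is continuous outside a closed set of zero $\alpha$-dimensional Hausdorff measure.*

A line of discontinuities in $\mathbb R^3$ is allowed if $a$ is invariant along the line [5].

In the other direction, Nadirashvili [12] showed that uniqueness can fail for measurable fields when $d\ge3$; see also [14]. Those constructions do not confine the discontinuities to a prescribed set. To my knowledge it was not known whether uniqueness can fail with discontinuities on a line segment, or for time-dependent fields when $d=2$.

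### New results

**Theorem 1.** *Let $d\ge3$ and $1\le p<d$. Let $E\subset\mathbb R^d$ be closed with $\dim_HE>0$. There is a uniformly elliptic field $a(x)$ with the following properties.*

*(a) It is $C^\infty$ outside a compact null subset of $E$, and $a-I$ is a compactly supported element of $W^{1,p}$.*

*(b) From every starting point, (1) has two weak solutions with different laws.*

*(c) In some ball, the Dirichlet problem with $F=0$ and $\varphi=x_1x_2$ has two good solutions that differ at every interior point.*

The range $p<d$ is optimal, since $W^{1,d}\subset\mathrm{VMO}$. Together with Safonov's theorem, Theorem 1 gives a complete characterization.

**Corollary 2.** *Let $d\ge3$ and let $E\subset\mathbb R^d$ be closed. Weak uniqueness holds for every uniformly elliptic field $a(x)$ that is continuous outside $E$ if and only if $\dim_HE=0$.*

**Theorem 3.** *Let $d\ge2$ and let $S\subset[0,1]$ be closed.*

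*(a) If $\dim_HS>0$, there is a uniformly elliptic field $a(t,x)$, smooth outside $S\times\{0\}$, such that for every $x$ equation (1) has two weak solutions with $X_0=x$ and different laws at time $1$.*

*(b) If $\dim_HS=0$, weak uniqueness on $[0,1]$ holds for every uniformly elliptic field that is continuous outside $S\times\mathbb R^d$.*

So neither the planar uniqueness theorem nor the one-point uniqueness theorem extends to time-dependent fields. The invariance principle fails as well.

**Corollary 4.** *Let $a$ be the field constructed for Theorem 3(a). There are $\varepsilon_j\to0$ and zero-drift Markov chains $X^j$, started at $0$, with uniformly bounded increments and uniformly elliptic covariances, such that the following holds. The covariance of step $l$ from $x$ is $2a(l/j,x/\sqrt j)$ whenever $|x|\ge\varepsilon_j\sqrt j$, but $j^{-1/2}X^j_j$ does not converge in law.*

The ellipticity constants of our examples are large and depend on the set. By Safonov's theorem this dependence cannot be avoided in Theorem 1.

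### Method

A small ball in which the field is perturbed acts as a slightly biased coin, whose outcome is the sign of $x_1x_2$ at exit. We connect several such balls so that they drive a random walk on $\{-m,\dots,m\}$. The final position of the walk decides in which direction the particle is ejected on a larger scale.

The walk takes about $m^2$ steps, each with influence $1/m$, so a small bias is multiplied by about $m$. Entering and leaving the device cost only a constant factor, whatever the ratio of scales. A set of positive dimension branches often enough for the gains to beat the losses. A perturbation on an arbitrarily small scale then has a macroscopic effect.

Restoring a noisy signal by voting goes back to von Neumann [16]. Reading off coefficients from a saddle-shaped function is a standard device, used recently in [11]. Thin wires are used to produce nonlocal effects for divergence-form operators in [2].

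## 2. Cells and amplifiers

### Notation

We treat two cases together. In both, $\nabla$ is the spatial gradient.

- **Case (E).** Here $d\ge3$, $Z=Y=\mathbb R^d$ and $z=x$. Put $L_a=\sum a_{ij}\partial_{ij}$ and $\mathcal H\phi=\nabla^2\phi$.
- **Case (T).** Here $d\ge2$, $Z=\mathbb R\times\mathbb R^d$, $Y=\mathbb R\times\{0\}$ and $z=(t,x)$. We use $|z|=\max(|t|^{1/2},|x|)$ and the dilations $rz=(r^2t,rx)$. Put $L_a=\partial_t+\sum a_{ij}\partial_{ij}$, and let $\mathcal H\phi$ be the block matrix $\operatorname{diag}(\partial_t\phi,\nabla^2\phi)$.

In both cases $\mathcal H\phi\ge0$ implies $L_a\phi\ge0$ for every field $a$. Write $L=L_I$. Let $\Gamma$ be the Newtonian kernel or the backward heat kernel, so that $L\Gamma=-\delta_0$.

Balls $B(z,r)$ refer to $|\cdot|$, and $B_r=B(0,r)$. Put $A=\overline B_2\setminus B_1$. Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline B_1$. Define
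$$[\phi]_\Omega=\inf_\ell\sup_\Omega\big(|\phi-\ell|+|\nabla(\phi-\ell)|+|\mathcal H\phi|\big),$$
where $\ell$ ranges over affine functions of $x$ and matrices carry the operator norm.

We use two standard facts throughout.

**(F1)** A bounded smooth field with bounded derivatives, possibly degenerate, has a square root that is Lipschitz in $x$. The solution of (1), called the *$a$-diffusion*, is then unique and strong Markov. Its law is continuous in the starting point, and in $a$ under uniform convergence [15, Thms 5.2.3 and 11.1.4].

**(F2)** For fixed smooth $F$, locally bounded families of solutions of $L\phi=-F$ are precompact in $C^\infty_{\rm loc}$. In particular, bounded pointwise convergence of solutions implies convergence in $C^\infty_{\rm loc}$.

### The model functions

Let $Q(x)=x_1x_2$ and $J=\nabla^2Q$. Fix a nonnegative $f_0\in C_c^\infty(B_3)$ that is positive on $\overline B_2$ and has integral $1/2$. In case (E) take it radial. In case (T) take $f_0=\phi_1(t)\phi_2(x)$, where $\phi_1$ and $\phi_2$ are nonincreasing functions of $|t|$ and $|x|$.

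Put $P_0=-\Gamma*f_0$, so that $LP_0=f_0$. The matrix $\mathcal HP_0(0)$ is positive definite. In case (E) this follows from symmetry. In case (T), the function $\phi_3(s)=(e^{s\Delta}\phi_2)(0)$ is positive and strictly decreasing, and
$$\partial_tP_0(0)=-\int_0^\infty\phi_1'\phi_3,\qquad \nabla^2P_0(0)=-\frac1d\Big(\int_0^\infty\phi_1\phi_3'\Big)I .$$
Fix $\theta\in(0,1/2)$ such that $\mathcal HP_0\ge0$ on $B_\theta$.

**Lemma 5 (gluing).** *There is $\eta\in(0,1/2)$ with the following property. Let $u_1,u_2,w_1,w_2$ be smooth on $B_3$. Suppose that $Lu_j=0$ near $A$ and*
$$[u_j-Q]_A<\eta,\qquad [w_j-P_0-\Gamma]_A<2\eta\qquad(j=1,2).$$
*After suitable affine functions are added to $u_2$ and $w_2$, put*
$$\tilde u=(1-\chi)u_1+\chi u_2,\qquad \tilde w=(1-\chi)w_1+\chi w_2,\qquad \tilde a=I-\frac{L\tilde u}{2\partial_{12}\tilde u}\,J .$$
*Then on $A$ we have $|\tilde a-I|\le1/2$, $L_{\tilde a}\tilde u=0$ and $L_{\tilde a}\tilde w>0$. Moreover $\tilde a=I$ near $\partial A$.*

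*Proof.* Subtract affine functions from $u_1$ and $w_1$, to be restored at the end. We may then arrange that all four bounds hold with $\ell=0$. On $A$ this gives
$$\mathcal H\tilde u=\mathcal HQ+O(\eta),\qquad \mathcal H\tilde w=\mathcal H(P_0+\Gamma)+O(\eta).$$
Hence $\tilde a=I+O(\eta)$ and $L_{\tilde a}\tilde w=f_0+O(\eta)$, which is positive for small $\eta$. The identity $L_{\tilde a}\tilde u=0$ holds by construction. Finally, $L\tilde u=0$ near $\partial A$, where $\chi$ is locally constant. ∎

Fix this $\eta$. Choose a nonnegative $f_1\in C_c^\infty(B_1)$ of integral $1$, radial in $x$, and so concentrated that $[\Gamma*f_1-\Gamma]_A<\eta$. Put
$$f=f_1-f_0,\qquad P=\Gamma*f .$$
Then $\int f=1/2$, $f\le0$ outside $B_1$, and $[P-P_0-\Gamma]_A<\eta$.

### Cells

For a ball $C=B(z,3r)$ we write $\phi^C(\zeta)=\phi(z+r\zeta)$, and call $\zeta$ the *chart* of $C$. The *core* of $C$ is $B(z,r)$.

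Given $(a,u,v)$, we call $C$ a *cell with parameters* $(\lambda,\tau,s)$, where $\lambda,s>0$ and $\tau\in\mathbb R$, if $a=I$ on $C$ and
$$\Big[\frac{u^C}{\lambda}-Q\Big]_{B_3}<\eta,\qquad \Big[\frac{(v-\tau u)^C}{s\lambda}-P\Big]_{B_3}<\eta . \tag{2}$$

A *system* on an open set consists of a smooth positive definite field $a$, smooth functions $u,v$, and finitely many disjoint cells, such that
$$L_au=0\ \text{ everywhere},\qquad L_av\ge0\ \text{ outside the cores of the cells}.$$
Informally, $s$ is the bias that a cell must supply in order to compensate for the failure of $L_av\ge0$ in its core.

For $0<\delta<1/10$, a *$\delta$-configuration* is a finite family of balls $C_i=B(z_i,3r)$ with
$$z_i\in Y,\qquad |z_i|\le\delta,\qquad r\le\delta^2,\qquad |z_i-z_j|\ge r/\delta\quad(i\ne j).$$
It is also a $\delta'$-configuration for every larger $\delta'$.

**Proposition 6 (amplifier).** *There is a constant $H\ge2$ with the following property. For each integer $m\ge1$ there are $k(m)$ and $\delta(m)$, with $k(1)=1$, such that every $\delta(m)$-configuration of $k(m)$ balls is the family of cells of a system $(a,U,V)$ on $B_3$ satisfying:*

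1. *$a=I$ outside $B_{1/2}$;*
2. *$[U-Q]_A<\eta$ and $[V-P_0-\Gamma]_A<\eta$;*
3. *the parameters $(\lambda_i,\tau_i,s_i)$ of the cells satisfy $s_i\le H/m$.*

The essential point is that $H$ depends neither on $m$ nor on the configuration. The proof occupies Sections 4–6.

**Lemma 7 (insertion).** *Let $C$ be a cell of a system, with parameters $(\lambda,\tau,s)$. Take an amplifier from Proposition 6, placed in the chart of $C$. By a change inside $C$ we obtain a system in which $C$ is replaced by the cells of the amplifier, with parameters*
$$(\lambda\lambda_i,\ \tau+s\tau_i,\ ss_i).$$
*The new field is that of the amplifier on the core of $C$, and is within $1/2$ of $I$ on the rest of $C$.*

*Proof.* Work in the chart of $C$. Apply Lemma 5 to
$$u_1=u/\lambda,\qquad w_1=(v-\tau u)/(s\lambda),\qquad u_2=U,\qquad w_2=V.$$
Replace $u$ by $\lambda\tilde u$ and $v$ by $\tau\lambda\tilde u+s\lambda\tilde w$. Use the field of the amplifier on $B_1$ and $\tilde a$ on $A$. The equation and the inequality follow from Lemma 5 and Proposition 6. On $B_1$ the new functions are $\lambda U$ and $\tau\lambda U+s\lambda V$, up to affine functions, which gives the stated parameters. ∎

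## 3. Proof of Theorems 1 and 3(a)

### A tree of cubes

In case (T) put $E=S\times\{0\}$. By Frostman's lemma there are $\alpha\in(0,1)$ and a nonzero measure $\mu$, supported on a compact subset of $E$, such that $\mu(B(z,r))\le r^{2\alpha}$ for all balls. In case (T) we take the support inside $(0,1)\times\{0\}$.

Let $D=d$ in case (E) and $D=2$ in case (T). Fix
$$m\ge H^{1+2D/\alpha},\qquad k=k(m),\qquad \delta=\min(\delta(1),\delta(m)).$$
Then fix a large integer $b$, and define $\beta>0$ by $b^{\alpha\beta/2}=H$.

A *cube of scale $r$* is a half-open cube in $Y$ of side $\delta r/\sqrt d$ in case (E), and a half-open interval of length $\delta^2r^2$ in case (T). Such a cube $G$, with centre $z$, lies in $B(z,\delta r)$ and splits into $b^D$ cubes of scale $r/b$. We associate with it the ball $B(z,3r)$ and the density
$$\Theta(G)=\mu(G)/r^\alpha\le r^\alpha .$$

When $\mu(G)>0$, we choose the children of $G$ among its subcubes as follows.

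**(i)** If some subcube $G'$ has $\mu(G')\ge b^{-\alpha/2}\mu(G)$, take one such cube as the only child. Then $\Theta(G')\ge b^{\alpha/2}\Theta(G)$, so
$$\Theta(G')^\beta\ge H\,\Theta(G)^\beta .$$

**(ii)** Otherwise, consider the subcubes of mass at least $\frac12b^{-D}\mu(G)$. They carry at least half the mass, so there are at least $\frac12b^{\alpha/2}$ of them. The number of subcube centres within distance $r/(b\delta)$ of a given one is bounded independently of $b$. For large $b$ we can therefore choose $k$ of these subcubes with centres at mutual distance at least $r/(b\delta)$. These are the children. If $b^\alpha\ge2$, each satisfies $\Theta(G')\ge b^{-D}\Theta(G)$, so
$$\Theta(G')^\beta\ge H^{-2D/\alpha}\Theta(G)^\beta\ge (H/m)\,\Theta(G)^\beta .$$

If $b\ge\delta^{-2}$, the balls of the children form a $\delta$-configuration in the chart of the parent. Only finitely many configurations can occur. Fix an amplifier for each, with parameter $1$ in case (i) and $m$ in case (ii). Let $\tau_*$ be the largest $|\tau_i|$ in this finite list.

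### The field

Choose a root cube $G_0$ of positive mass and small scale $r_0\le1$. We write all functions in its chart. Start from the system on $Z$ given by
$$a_0=I,\qquad u_0=Q,\qquad v_0=s_0P,\qquad s_0=\varepsilon\,\Theta(G_0)^\beta,$$
whose only cell is $B_3$. The number $\varepsilon>0$ is chosen below.

Apply Lemma 7 to all cells, generation by generation. This gives systems $(a_n,u_n,v_n)$ whose cells are the balls of the cubes of generation $n$. By induction and the inequalities in (i) and (ii), the cell of such a cube $G$ satisfies
$$s\le\varepsilon\,\Theta(G)^\beta\le\varepsilon H^{-2n},\qquad\text{and hence}\qquad |\tau|\le2\varepsilon\tau_* . \tag{3}$$
The fields $a_n$ have a common ellipticity constant, because the list of amplifiers is finite.

Let $K_n$ be the union of the closed cells of generation $n$. These sets decrease, and $|K_n|=O(k^nb^{-nd})\to0$ for large $b$. Every cube of the tree meets $E$, so $K=\bigcap K_n$ is a compact subset of $E$. Define $a=a_n$ outside $K_n$, and $a=I$ on $K$. This field is uniformly elliptic, smooth outside $K$, and equal to $I$ outside $B_3$.

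In case (E), the function $u_n$ is harmonic in each of its cells. By (2) and interior estimates, the gluing fields $\tilde a$ have uniformly bounded gradients in their charts. Hence
$$\|a_{n+1}-a_n\|_{W^{1,p}}^p=O\big((kb^{p-d})^n\big).$$
Taking $b^{d-p}>k$ proves Theorem 1(a).

### Two approximations

Let $a_n^\pm$ equal $I\pm\frac12\chi J$ in the chart of each cell of generation $n$, and $a_n$ elsewhere. These fields are smooth, have a common ellipticity constant, and equal $a$ outside $K_n$. We claim that, for small $\varepsilon$,
$$L_{a_n^\pm}(\pm u_n)\ge0,\qquad L_{a_n^\pm}(\pm u_n+v_n)\ge0\qquad\text{on all of }Z. \tag{4}$$

Outside the cells this holds by the definition of a system. In the chart of a cell, the two expressions are
$$\chi\,\partial_{12}u_n\qquad\text{and}\qquad Lv_n+\chi\,\partial_{12}(u_n\pm v_n).$$
By (2), we have $\partial_{12}u_n\ge\lambda/2$ and $\mathcal H(v_n-\tau u_n)=O(s\lambda)$. By (3), if $\varepsilon$ is small then in every cell
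$$\partial_{12}(u_n\pm v_n)\ge\lambda/8,\qquad |Lv_n|\le\lambda/8 .$$
Since $\chi=1$ on the core and $Lv_n\ge0$ outside it, (4) follows.

*Case (E).* Fix $\rho>3$. Let $U_n^\pm$ solve $L_{a_n^\pm}U=0$ in $B_\rho$ with boundary values $Q$. Outside $B_3$ we have $u_n=Q$ and $v_n=s_0\Gamma/2$. By (4) and the maximum principle,
$$\pm(U_n^\pm-u_n)\ge\tfrac12s_0\big(\Gamma-\Gamma(\rho e_1)\big)>0\qquad\text{on }B_\rho\setminus B_3 .$$
The left side is a supersolution by (4), so in $B_3$ it is at least its minimum over $\partial B_3$. Adding the inequalities for the two signs gives
$$\liminf_{n\to\infty}\,(U_n^+-U_n^-)>0 \tag{5}$$
at every point of $B_\rho$.

*Case (T).* Since $\int f>0$, there is $t_0>9$ with $P(-t_0,0)>0$. If $r_0$ is small, the original times $0$ and $1$ become chart times $t_-<-t_0$ and $t_+>9$. Let $U_n^\pm(t,x)=\mathbb E_{t,x}Q(X_{t_+})$ for the $a_n^\pm$-diffusion.

At time $t_+$ we have $u_n=Q$ and $v_n=0$. Hence (4) and Itô's formula give
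$$\pm(U_n^\pm-u_n)\ge\max(v_n,0).$$
For $t\le-t_0$ the left side solves the backward heat equation. At time $-t_0$ the right side is independent of $n$ and not identically zero. Therefore (5) holds at $(t_-,x)$ for every $x$.

### Passage to the limit

The laws of the $a_n^\pm$-diffusions from a fixed starting point are tight. By Krylov's estimate [6, Ch. 2], the expected time spent in a small neighbourhood of $K$, up to a fixed time, is small uniformly in $n$. The same bound holds for limit laws. Outside such a neighbourhood, $a$ is continuous and $a_n^\pm=a$ for large $n$. Hence every limit law solves the martingale problem for $a$.

Along a subsequence, $U_n^\pm$ converges to the expectation of $Q$ under the corresponding limit law. In case (T), $Q$ is evaluated at time $t_+$. In case (E), it is evaluated at the exit from $B_\rho$; the exit point is an almost surely continuous functional because $a=I$ near $\partial B_\rho$. By (5), the two limit laws differ. Since $\rho$ is arbitrary, this proves Theorems 1(b) and 3(a).

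In case (E), the Krylov–Safonov estimate [10] gives uniformly convergent subsequences of $U_n^\pm$. Their limits are good solutions, and they differ everywhere by (5). Returning to the original coordinates changes $Q$ only by a positive factor and an affine function. This proves Theorem 1(c). ∎

## 4. Reduction to a network

Given a configuration, let $F$ be the function that vanishes outside the balls $C_i$ and satisfies $F^{C_i}=r^{-2}f$.

**Proposition 8.** *There are constants $c>0$ and $R\in(0,\theta/3)$, and smooth functions $h,g$ on $B_4$ with*
$$[h-Q]_{B_3}<\eta,\qquad [g-P]_{B_3}<\eta,$$
*such that the following holds. For each $m\ge1$ there are $k$ (equal to $1$ if $m=1$), $\lambda\ge c/m$, $N\ge cm^2$ and real numbers $\beta_i$ with the property below.*

*Every sequence of $\delta$-configurations of $k$ balls with $\delta\to0$ has a subsequence along which there are smooth positive definite fields $a$ and smooth functions $U,W$ on $B_3$ satisfying the following. We have $a=I$ outside $B_{3R}$ and on each $C_i$, as well as $L_aU=0$ and $L_aW=-F$. With the balls suitably labelled,*
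$$[U^{C_i}-\lambda h]_{B_3}\to0,\qquad [W^{C_i}-\beta_ih-g]_{B_3}\to0, \tag{6}$$
$$\limsup\,[U-Q]_A<\eta,\qquad \limsup\,[W/N-\Gamma]_A<\eta . \tag{7}$$

*Proof of Proposition 6.* Put $H=\max(2,c^{-2})$. If no $\delta(m)$ exists, there is a sequence of $\delta$-configurations with $\delta\to0$ that admit no amplifier. Apply Proposition 8 and put $V=P_0+W/N$.

We have $L_aP_0\ge0$, since $\mathcal HP_0\ge0$ on $B_\theta$ and $a=I$ elsewhere. Also $F\le0$ outside the cores. Thus $L_aV\ge0$ outside the cores.

Since $[P_0^{C_i}]_{B_3}\to0$, (6) shows that each $C_i$ is eventually a cell for $(a,U,V)$, with parameters
$$\Big(\lambda,\ \frac{\beta_i}{N\lambda},\ \frac1{N\lambda}\Big).$$
Here $1/(N\lambda)\le H/m$. Together with (7), this gives an amplifier, a contradiction. ∎

In both proofs of Proposition 8 we first fix a large number $M$, then a small $R$, then $m$. Finally we let $\delta\to0$.

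## 5. Proof of Proposition 8 in case (T)

### The functions $h$ and $g$

Let $\omega(y)=\max(-1,\min(1,2y))$, and put
$$h_0(t,\cdot)=e^{(1-t)\Delta}\big[\omega(x_1)\omega(x_2)\big]\qquad(t<1).$$
This is a product of an odd function of $x_1$ and an odd function of $x_2$, each with positive spatial derivative. Hence $h_0=c_0Q+O(|z|^3)$ with $c_0>0$.

Put $c_1=c_0/M^2$, $h(z)=h_0(z/M)/c_1$ and $g=P$. Fix $M>5$ so large that $[h-Q]_{B_3}<\eta$ and
$$\gamma:=P(-M^2,0)>0 .$$

### Moves

If $a'(x)$ is a smooth compactly supported field, the $a'$-diffusion is a bounded martingale and therefore converges. We call the transition from its starting point to its limit a *move*. We use three kinds of move. Let $\psi_\delta(x)$ be a smooth cutoff equal to $1$ for $|x|\le2\delta$ and to $0$ for $|x|\ge3\delta$.

- **Gathering.** Take $a'=\psi\,x\otimes x$, where $\psi>0$ exactly on $\{|x|<2R\}$. A point $x$ of this set goes to $0$ with probability $1-|x|/(2R)$, and otherwise to the sphere $|x|=2R$.

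- **Rounding.** Take $a'=\psi_\delta\operatorname{diag}\big(\cos^2(\pi x_l/(Mr))\big)_{l\le d}$. From a point with $|x|\le\delta$, the coordinates move independently to neighbouring points of $Mr(\mathbb Z+\frac12)$. The result lies in the finite set
$$\mathcal L=\{p\in Mr(\mathbb Z+\tfrac12)^d:\ |p|\le2\delta\}.$$
The expected sign of $Q$ at the result is $\omega(x_1/(Mr))\,\omega(x_2/(Mr))$.

- **Sliding** along a segment with direction $e$. Take $a'=\psi\,e\otimes e$, where $\psi$ is positive on the open segment, zero at its endpoints, and supported in a small neighbourhood of it. A point of the segment goes to the endpoints, preserving its mean. We can keep any finite set off the segment fixed.

To *send $p$ to $y$* means to slide along the segment that starts at $y$, passes through $p$, and continues for a distance $R$ beyond $p$. A particle at $p$ then reaches $y$ with probability $R/(R+|y-p|)$.

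### An idealized process

Let $k=m^2(2m-1)$. Write $z_j=(t_j,0)$ with $t_1<\dots<t_k$. Let $i_1,\dots,i_k$ be the list $-m+1,\dots,m-1$ repeated $m^2$ times. The *slots* $\{|t-t_j|\le2M^2r^2\}$ are disjoint for small $\delta$.

For $|i|\le m$, choose unit vectors $\xi_i$ with $Q(\xi_i)=i/(2m)$, and points $q_i$ with $\sqrt\delta<|q_i|<2\sqrt\delta$. Mark the origin, the points of $\mathcal L$, and the points $q_i$ and $q_i\pm R\xi_i$. Since $d\ge2$, for almost every choice of the $q_i$ no segment used below contains a marked point other than those defining it. Make such a choice, and let each slide fix all other marked points.

The background field is $\psi_*(z/R)I$. Here $\psi_*$ is a fixed smooth function with values in $[0,1]$ that vanishes exactly on $\overline B_2$ and equals $1$ outside $B_3$. It freezes the particle in the cylinder $\overline B_{2R}$.

Fix a smooth even function $\vartheta\ge0$ that equals $1$ on $[-16,16]$, is supported in $(-2M^2,2M^2)$, and has integral $2M^2$. Inside the cylinder we do the following. Moves are performed instantaneously, at distinct times in $(-4R^2,4R^2)$ outside the slots.

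1. Before all slots, gather, and then send $0$ to $q_0$.
2. Just before slot $j$, send $q_{i_j}$ to $0$. During the slot, add the field $\vartheta((t-t_j)/r^2)\psi_\delta(x)I$. Just after the slot, round, and then send each $p\in\mathcal L$ in turn to $q_{i_j+\operatorname{sgn}Q(p)}$.
3. After all slots, slide along $[q_i-R\xi_i,\,q_i+R\xi_i]$ for each $i$.

For this process and $t<16$, put
$$U(t,x)=\mathbb E_{t,x}Q(X_{16}),\qquad W(t,x)=\mathbb E_{t,x}\int_t^\infty F(t',X_{t'})\,dt' .$$

No path crosses the sphere $|x|=2R$ while $|t|\le4R^2$. Outside the cylinder the field is scalar, so $Q(X)$ is a martingale there. Inside it, $|Q|\le2R^2$. Hence
$$|U-Q|\le4R^2 . \tag{8}$$
Also, $\int|F|\,dt$ is bounded along every path by a constant depending only on $k$. So events of probability $o(1)$ are negligible for both $U$ and $W$.

### The limit $\delta\to0$

Consider a particle that is gathered to $0$. With probability $1-o(1)$, all of its at most $2k+1$ sendings succeed, and it stays in $\{|x|<\delta\}$ during the slots that it visits.

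In the chart of such a slot the particle is, up to a deterministic time change that is the identity on $[-16,16]$, an $I$-diffusion run from $(-M^2,0)$ until time $M^2$. Its expected contribution to $\int F$ tends to $\gamma$. It leaves with either sign of $Q$ with probability $\frac12+o(1)$.

In the limit, therefore, the index $i$ of its position $q_i$ performs a simple random walk from $0$, stopped at $\pm m$. The walk steps in slot $j$ exactly when it is at $i_j$. So it steps at least once in each of the $m^2$ rounds until it is stopped.

Let $T$ be the exit time of simple random walk from $(-m,m)$. Optional stopping gives $\mathbb E(T\wedge m^2)\ge m^2\mathbb P(T\le m^2)$. Trivially, also $\mathbb E(T\wedge m^2)\ge m^2\mathbb P(T>m^2)$. Hence the expected number $n_*$ of steps satisfies $n_*\ge m^2/2$.

Now start at a point $z\in B_4$ of the chart of $C_j$. In the limit, the first step has mean $h_0(z/M)=c_1h(z)$, and later steps have mean zero. A final index $i$ gives the expected value $R^2i/(2m)$ for $Q$. Therefore
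$$U^{C_j}\to\frac{R^2}{2m}\,(i_j+c_1h),\qquad W^{C_j}\to P+\beta_jh+\text{const},$$
where the constants depend only on $m$ and $j$. By (F2), this is (6) with $\lambda=c_1R^2/(2m)$.

Outside $B_{3R}$ we have $W\to\gamma n_*\Pi$, where $\Pi(z)$ is the probability of being gathered to $0$. By scaling, $\Pi(z)=\Pi_1(z/R)$ for a fixed bounded function $\Pi_1$. Outside $\overline B_3$ this function solves $L\Pi_1=0$. It vanishes for large $t$ and is positive for $t<-9$.

Cutting $\Pi_1$ off near the origin shows that $\Pi_1=\Gamma*\phi$ outside a bounded set, for some $\phi\in C_c^\infty$. For very negative $t$ we get $\int\phi=\int\Pi_1(t,x)\,dx>0$. With $\sigma=R^d\int\phi$, it follows that $\Pi/\sigma\to\Gamma$ smoothly near $A$ as $R\to0$.

By this and (8), we can fix $R$, independently of $m$, so that (7) holds with $N=\gamma n_*\sigma\ge\gamma\sigma m^2/2$.

### Realization by a smooth elliptic field

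Fix the configuration. Replace each move by adding $\alpha(t)a'(x)$ to the field, where $\alpha\ge0$ is smooth and supported in a short interval around the time of the move. We take these intervals disjoint from each other and from the slots. The effect is to run the $a'$-diffusion for time $\int\alpha$.

Let these integrals tend to infinity one at a time, in chronological order. At each stage, the functions $U,W$ just after the current interval are continuous by (F1). Their values just before it therefore converge pointwise to those given by the instantaneous move. The bounds above remain valid, so bounded convergence carries this to earlier times.

By (F2), we can thus approximate the idealized $U$ and $W$ as closely as we wish, with derivatives, near $A$ and near each $\overline C_j$. Finally, replace the field $a$ by $(1-\varepsilon)a+\varepsilon I$ for a small $\varepsilon>0$, and use (F1) and (F2) once more. The resulting $U$ and $W$ are smooth and solve the required equations. ∎

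## 6. Proof of Proposition 8 in case (E)

Without a clock, the moves must be separated in space. We do this with thin wires, which a diffusion in dimension $d\ge3$ does not see except at designated entry points.

### Traps and wires

Fix a smooth $\psi:[0,\infty)\to[0,1]$ that equals $0$ on $[0,\frac12]$ and $1$ on $[\frac34,\infty)$. A *trap* is a closed ball $\overline B(p,\rho)$ on which
$$a(x)=(1-\psi)\,\rho^{-2}(x-p)\otimes(x-p)+\psi I,\qquad \psi=\psi(|x-p|/\rho).$$
Inside a trap, $|X-p|$ is a nondegenerate one-dimensional diffusion, and it is a geometric Brownian motion below $\rho/2$. So the process converges to $p$ with positive probability. We then say that it is *trapped at $p$*.

Let $a$ be a smooth field that equals $I$ outside $B_1$, has finitely many disjoint traps, and is positive definite outside them. A continuous local martingale that stays bounded converges and has finite quadratic variation. Hence the $a$-diffusion either leaves $B_4$, at a time $T$, or is trapped.

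Suppose that each trap centre $p$ lies on a closed segment $\Sigma_p\subset B_1$, called its *wire*. We require that:

- the wires are disjoint, and $\Sigma_p$ meets no other trap;
- the endpoints of the wires lie outside the traps, and $a=I$ near them.

Let $\nu_p$ be the probability measure on the endpoints of $\Sigma_p$ with mean $p$. Let $O$ be the set of points of $B_4$, outside the traps and wires, near which $a=I$.

For data $\Phi\in C_c^\infty(O)$ and $\varphi\in C(\partial B_4)$, put
$$V_0(x)=\mathbb E_x\Big[\int_0^T\Phi(X_t)\,dt+\varphi(X_T)1_{\{T<\infty\}}\Big],\qquad \Pi_p(x)=\mathbb P_x(T=\infty,\ X_t\to p).$$
Define $V$ by
$$V=V_0+\sum_pc_p\Pi_p,\qquad c_p=\nu_p(V). \tag{9}$$
This linear system for $(c_p)$ has a unique solution, because $\sum_p\Pi_p<1$ at every endpoint. Thus $V$ is the value function of the process that restarts with law $\nu_p$ whenever it is trapped at $p$.

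**Lemma 9 (wires).** *Given finitely many pairs $(\Phi,\varphi)$, there are smooth positive definite fields $a_n$ with the following properties. We have $a_n(x)=I$ whenever $a(x)=I$ and $x$ is at distance at least $1/n$ from the wires. For each pair, the solutions of $L_{a_n}V_n=-\Phi$ in $B_4$ with boundary values $\varphi$ converge to $V$ in $C^\infty_{\rm loc}(O)$.*

*Proof.* **Step 1: the $a$-diffusion started off the wires never hits them.** Use coordinates $(x_1,x')$ in which a given wire lies on the first axis. In its own trap, $L_a\log|x'|\ge-\rho^{-2}$.

Near any other point of the wire, $a$ is positive definite. Put $\varrho^2=x'\cdot\hat a(x_1)^{-1}x'$, where $\hat a(x_1)$ is the transverse block of $a(x_1,0)$. Then
$$L_a\log\varrho=(d-3)\varrho^{-2}+O(\varrho^{-1}),\qquad L_a\varrho=(d-2)\varrho^{-1}+O(1).$$
So $\log\varrho$ plus a large multiple of $\varrho$ is a subsolution near the wire. Both barriers tend to $-\infty$ on the wire, and the claim follows from Itô's formula.

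**Step 2: a modified field.** Let $e$ be the direction of $\Sigma_p$, and put $\Sigma_p'=\Sigma_p\setminus B(p,\rho/4)$. Choose a smooth function $\xi_\varepsilon$, with values in $[0,1]$, that equals $1$ at $p$ and on the $\varepsilon$-neighbourhood of $\Sigma_p'$. Take it supported in the union of $\overline B(p,\varepsilon^2)$ and the $2\varepsilon$-neighbourhood of $\Sigma_p'$. Near each wire, replace $a$ by
$$a_\varepsilon=(1-\xi_\varepsilon)a+\xi_\varepsilon\,e\otimes e .$$

Now $\operatorname{tr}a_\varepsilon>0$ everywhere, so the $a_\varepsilon$-diffusion leaves every bounded set. For this diffusion put
$$V_\varepsilon(x)=\mathbb E_x\Big[\int_0^T\Phi(X_t)\,dt+\varphi(X_T)\Big].$$
These functions are uniformly bounded for small $\varepsilon$, because $|\Phi|\le\|\Phi\|_\infty\operatorname{tr}a_\varepsilon$ and $2\,\mathbb E\int_0^T\operatorname{tr}a_\varepsilon\,dt\le16$.

By (F2), a subsequence converges in $C^\infty_{\rm loc}(O)$ to some $\widetilde V$. Near an endpoint, $\widetilde V$ is bounded and harmonic off a segment. Segments are polar, so $\widetilde V$ extends harmonically to a neighbourhood of each endpoint.

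**Step 3: $V_\varepsilon\to\nu_p(\widetilde V)$ uniformly on $\overline B(p,\varepsilon^2)$.** Start at a point $x$ of this ball. For small $\kappa\ge\varepsilon$, let $Y_\kappa$ be the exit point from the $\kappa$-neighbourhood of $\Sigma_p$. It has mean $x$.

In the $\varepsilon$-neighbourhood, $a_\varepsilon$ is a nonnegative combination of $(x-p)\otimes(x-p)$ and $e\otimes e$. So the transverse component $X'$ stays on its ray, and $|X'|$ is a martingale. It reaches $\varepsilon$ with probability at most $\varepsilon$. Otherwise $Y_\varepsilon$ is within $\varepsilon$ of an endpoint. Hence the law of $Y_\varepsilon$ tends to $\nu_p$.

The variance of $Y_\kappa$ is at least that of $Y_\varepsilon$. Among laws on $\Sigma_p$ with mean $p$, the law $\nu_p$ is the unique one of maximal variance. So the law of $Y_\kappa$ also tends to $\nu_p$ as $\varepsilon\le\kappa\to0$, uniformly in $x$.

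In the identity $V_\varepsilon(x)=\mathbb E_xV_\varepsilon(Y_\kappa)$, let $\varepsilon\to0$ and then $\kappa\to0$. The claim follows from the convergence in $O$ and the continuity of $\widetilde V$ at the endpoints.

**Step 4: identification of the limit.** Start in $O$. The $a$-diffusion and the $a_\varepsilon$-diffusion agree until they reach the support of some $\xi_\varepsilon$. By Step 1, the closure of the $a$-trajectory up to time $T$ almost surely avoids every $\Sigma_p'$. It contains a trap centre $p$ only if the path is trapped at $p$.

Hence, for small $\varepsilon$, a path that exits $B_4$ avoids the supports altogether. A path trapped at $p$ first meets them in $\overline B(p,\varepsilon^2)$, at a time that tends to infinity. The strong Markov property, Step 3 and dominated convergence give
$$\widetilde V=V_0+\sum_p\nu_p(\widetilde V)\,\Pi_p .$$
This holds in $O$, and by continuity at the endpoints. Thus $\widetilde V=V$.

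Finally, replace $a_\varepsilon$ by $(1-\varepsilon')a_\varepsilon+\varepsilon'I$ and let $\varepsilon'\to0$. The traces are bounded below, so the exit times are uniformly integrable. Also, the field is $I$ near $\partial B_4$. By (F1) and (F2), the solutions converge to $V_\varepsilon$. A diagonal choice completes the proof. ∎

### The model node

Let $a^1$ be the following field on $\mathbb R^d$. It has four traps of radius $1/10$, centred at $(\pm1,\pm1,0,\dots,0)$, and equals $I$ elsewhere in $B_2$. Outside $B_3$ it equals
$$\hat x\otimes\hat x+d^{-1}(I-\hat x\otimes\hat x),\qquad \hat x=x/|x| .$$
In between it is a smooth radial convex interpolation.

The outer field is one of the recurrent fields of [4]: it annihilates $|x|^{1/d}$. So the process always returns to $\overline B_3$. From $\partial B_3$ it is trapped before leaving $B_4$ with probability bounded below. Hence it is almost surely trapped.

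Put $h_0(x)=\mathbb E_x\operatorname{sgn}Q(X_\infty)$. This function is harmonic in $B_1$, and odd in $x_1$ and in $x_2$. In $B_1\cap\{x_1,x_2>0\}$ it is the probability of being trapped before leaving the quadrant, so it is positive there. Its spherical harmonic expansion therefore gives $h_0=c_0Q+O(|x|^3)$ with $c_0>0$.

The *model node* is the field $a^1(x/M)$. Its *entry* is the point $Me_2$. Put
$$c_1=c_0/M^2,\qquad h(x)=h_0(x/M)/c_1,\qquad g(x)=\mathbb E_x\int_0^\infty f(X_t)\,dt,$$
where the expectation refers to the model node. Then $h(Me_2)=0$, and $h\to Q$ smoothly on compact sets as $M\to\infty$.

Let $g_0$ be the Green potential of $f$ in $B_M$. By scaling, $g_0-P=O(M^{2-d})$ on $B_4$. Since $\int f>0$, the function $M^{d-2}g_0$ tends to a positive constant on $\partial B_{M/2}$.

Decompose a path from $\partial B_M$ into its passages from $\partial B_{M/2}$ to $\partial B_M$. By scaling, their expected number is positive and bounded independently of $M$. Thus $0<g\le O(M^{2-d})$ on $\partial B_M$. Since $g-g_0$ is harmonic in $B_M$, we get $g\to P$ in $C^\infty_{\rm loc}(B_4)$.

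Fix $M>100$ such that $[h-Q]_{B_3}<\eta$, $[g-P]_{B_3}<\eta$ and
$$\gamma:=g(Me_2)>0 .$$

### The network

Let $k=2m-1$, and label the centres $z_i$ by $|i|<m$. Pass to a subsequence along which all directions $(z_i-z_j)/|z_i-z_j|$ converge. Put
$$e^\pm=(e_1\pm e_2+2e_3)/\sqrt6,\qquad e^0=(e_1+2e_3)/\sqrt5 .$$
Choose distinct unit vectors $\omega_i$, $|i|\le m$, within angle $1/10$ of $e_3$. Choose them generically, so that no $\omega_i$ is parallel to one of the limiting directions and no difference $\omega_i-\omega_j$ is parallel to $e^+$, $e^-$ or $e^0$. Put $q_i=\sqrt\delta\,\omega_i$.

At each $z_i$ and each $q_i$, place a copy of the model node scaled by $r$. Interpolate it to $I$ between the radii $r/(4\delta)$ and $r/(3\delta)$. For small $\delta$ these copies are disjoint. We call those at the $z_i$ *working nodes* and those at the $q_i$ *relays*. Add one more trap, the *inlet*, with centre $Re^0$ and radius $R^2$. Elsewhere put $a=I$.

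To *wire $p$ to $y$* means to use the segment that starts at $y$, passes through $p$, and continues for a distance $R$ beyond $p$. The wires are as follows.

1. Each trap of working node $i$ is wired to the entry of relay $i\pm1$. The sign is that of $Q$ at the trap centre in the model node.
2. For $|i|<m$, the traps of relay $i$ are wired to the entry of working node $i$.
3. Each trap centre $p$ of relay $\pm m$ has the wire $[p-Re^\pm,\,p+Re^\pm]$.
4. The inlet is wired to the entry of relay $0$.

We check the hypotheses of Lemma 9, for small $R$ and then small $\delta$.

Every wire has a direction $e$ with $|e\cdot e_3|\ge1/2$. In the model node, the origin, the entry and the trap centres lie in the $x_1x_2$-plane, at mutual distances at least $M$. So in the chart of a node, a wire through one of these points stays at distance at least $M/2$ from the others.

By the choice of the $\omega_i$, the distance from a wire to the centre of any node to which it is not attached, divided by $r$, tends to infinity. The wires of types 1–3 miss the inlet, since their limiting directions make an angle greater than $1/3$ with $e^0$. Thus each wire avoids all other traps and all the balls $B(z_i,4r)$.

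Since $d\ge3$, arbitrarily small generic rotations of the wires about their trap centres make them disjoint. We take these rotations so small that the endpoints move by $o(r)$. The whole network lies in a compact subset of $B_{3R}$.

By Lemma 9, it now suffices to prove (6) and (7) for the functions defined by (9). The data are $(\Phi,\varphi)=(0,Q)$ for $U$ and $(F,0)$ for $W$. Write $V$ for either function, and put $\iota=0$ for $U$ and $\iota=1$ for $W$.

### The limit $\delta\to0$

The system (9) has a fixed number of unknowns. The functions $V_0$ are uniformly bounded, by the passage count used for $g$. We identify the limits of the coefficients.

From a fixed point in the chart of a node, the probability of reaching the truncation radius tends to zero. So the trapping probabilities converge to those of the model node. The function $V_0$ converges to $\iota g$ in a working node and to $0$ in a relay.

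From a fixed point $x\ne0$, the probability of reaching $B_{2\sqrt\delta}$ tends to zero. So $V_0$ and the probability of being trapped at the inlet converge to the corresponding functions $\overline V_0$ and $\Pi$ for the field that has the inlet as its only trap and equals $I$ elsewhere. By (F2), all these convergences are locally uniform where the field is $I$.

Wires of types 1 and 2 deliver the particle to the intended entry with probability tending to $1$. The inlet wire does so with probability tending to $1/2$.

The limiting system is therefore that of a finite Markov chain that is almost surely killed. It is nonsingular, so the solutions of (9) converge. Let $y_i$ be the limit of $V$ at the entry of relay $i$. Let $y_*$ be the limit of $c_p$ at the inlet, and put $\overline V=\overline V_0+y_*\Pi$. Then
$$\begin{aligned}
y_i&=\iota\gamma+\tfrac12(y_{i-1}+y_{i+1})\qquad(|i|<m),\\
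y_{\pm m}&=\tfrac12\big(\overline V(Re^\pm)+\overline V(-Re^\pm)\big),\\
y_*&=\tfrac12\big(y_0+\overline V(2Re^0)\big).
\end{aligned}\tag{10}$$
Moreover $V\to\overline V$ smoothly near $A$, and in $C^\infty_{\rm loc}(B_4)$,
$$V^{C_i}\to\tfrac12(y_{i+1}+y_{i-1})+\tfrac12(y_{i+1}-y_{i-1})\,c_1h+\iota g . \tag{11}$$

**The function $W$.** Here $\overline V_0=0$ and $\gamma>0$, so all the $y$'s are nonnegative. By (10),
$$y_0=\gamma m^2+\tfrac12(y_m+y_{-m}),\qquad\text{and hence}\qquad y_*\ge\gamma m^2/2 .$$
Formula (11) gives the second half of (6).

The function $\Pi$ depends only on $R$. It is positive and harmonic in $B_4\setminus\overline B_{3R}$, and vanishes on $\partial B_4$. By Harnack's inequality and Bôcher's theorem, there are numbers $\sigma=\sigma(R)>0$ such that $\Pi/\sigma\to\Gamma-\Gamma(4e_1)$ smoothly near $A$ as $R\to0$. For small $R$, the second half of (7) therefore holds with $N=\sigma y_*\ge\sigma\gamma m^2/2$.

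**The function $U$.** First consider the solution $U$ for any smooth positive definite field that equals $I$ outside $B_{3R}$. The maximum $\mathcal M$ of $|U-Q|$ is attained in $\overline B_{3R}$. Comparison with $\mathcal M(3R/|x|)^{d-2}$ gives $|U-Q|\le\mathcal M/2$ on $\partial B_{6R}$. By the maximum principle, $|U|\le\mathcal M/2+18R^2$ in $B_{6R}$. It follows that $\mathcal M\le45R^2$.

This bound passes to both limits. Outside the inlet, therefore, $\overline V-Q$ is harmonic, is bounded by $45R^2$, and vanishes on $\partial B_4$. For small $R$ this gives the first half of (7).

Brownian motion from any of the four points $\pm Re^+,\pm Re^-$ hits the inlet with probability $O(R)$. So $\overline V=Q+O(R^3)$ at these points, uniformly in $m$. Since $Q(e^\pm)=\pm1/6$, we obtain $y_m-y_{-m}\ge R^2/4$ for small $R$.

By (10), $y_i$ is affine in $i$. So (11) gives the first half of (6), with
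$$\lambda=\frac{c_1(y_m-y_{-m})}{2m}\ge\frac{c_1R^2}{8m}.$$

None of the conditions on $R$ depends on $m$. This proves Proposition 8, and completes the proofs of Theorems 1 and 3(a). ∎

## 7. The remaining statements

**Proof of Theorem 3(b).** Fix $t_1\le1$ and $\varphi\in C_c^\infty(\mathbb R^d)$. Take smooth fields $a_n$, with a common ellipticity constant, that converge to $a$ locally uniformly outside $S\times\mathbb R^d$. Let $u_n$ be the bounded solution of $L_{a_n}u_n=0$ with $u_n(t_1,\cdot)=\varphi$. By the Krylov–Safonov estimate [10], a subsequence converges locally uniformly to a function $u$ that is globally Hölder continuous on $[0,t_1]\times\mathbb R^d$.

Let $X$ be any weak solution from $(t_0,x)$, and put $\phi(t)=\mathbb Eu(t,X_t)$. Then $\phi$ is Hölder continuous on $[t_0,t_1]$. On each compact time interval disjoint from $S$, the martingale problem is well posed and stable under the approximation [15, Thms 7.2.1 and 11.1.4]. So $\phi$ is constant on such intervals.

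A Hölder image of a set of dimension zero is null. The range of $\phi$ is therefore an interval of measure zero, and $\phi$ is constant. Thus $\mathbb E\varphi(X_{t_1})=u(t_0,x)$ for every solution. Uniqueness of one-time marginals from all starting points implies weak uniqueness [15, Thm 6.2.3]. ∎

**Proof of Corollary 2.** The "only if" part is Theorem 1. The "if" part is Safonov's theorem combined with Krylov's passage from good solutions to diffusions [8]. We recall that passage for completeness.

Fix a ball and a smooth function $F$. Choose smooth functions $\zeta_n$, with values in $(0,1]$, that equal $1$ near $E$ and tend to $0$ off $E$. Choose smooth $\Lambda$-elliptic fields $a_n$ with $|a-a_n|\le\zeta_n/(2\Lambda)$ on $\{\zeta_n<1\}$. Then $a(x)$ belongs to the set of matrices
$$(1-\zeta_n(x))\,a_n(x)+\zeta_n(x)\,a',\qquad (2\Lambda)^{-1}I\le a'\le2\Lambda I .$$

Consider the two Bellman equations obtained by taking the supremum and the infimum over this set, with right side $-F$ and zero boundary values. By the Evans–Krylov theory [7], they have solutions that are $C^2$ up to the boundary. By Itô's formula, these bound $\mathbb E_x\int_0^TF(X_t)\,dt$ from above and below for every weak solution, where $T$ is the exit time from the ball.

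Each of these functions solves a linear equation, and the coefficients of these equations tend to $a$ almost everywhere. Mollifying the coefficients and using the Aleksandrov estimate shows that all subsequential limits are good solutions. By Safonov's theorem, the limits coincide.

So all weak solutions have the same Green operator in every ball. Any two strong Markov selections therefore coincide, which gives weak uniqueness [15, §12.2]. ∎

**Proof of Corollary 4.** Use the fields $a_n^\pm$ of Section 3, in the original coordinates. Define
$$X^j_{l+1}=X^j_l+\sqrt{2a^{\pm}_{n(j)}\big(l/j,\,X^j_l/\sqrt j\big)}\;\xi_l ,$$
where the $\xi_l$ are independent and uniform on $\{-1,1\}^d$, and the sign is $(-1)^j$. The covariance is as stated, because $a_n^\pm=a$ for $|x|>3r_0b^{-n}$.

For fixed $n$ and a fixed sign, the rescaled chain converges to the $a_n^\pm$-diffusion, with uniformly bounded fourth moments. Let $n(j)\to\infty$ slowly enough. Then (5) shows that $\mathbb EQ(j^{-1/2}X_j^j)$ does not converge. By uniform integrability, $j^{-1/2}X^j_j$ does not converge in law. ∎
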